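\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\EE}{\mathbb{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\hk}{\mathsf{p}}
\newcommand{\jf}{\mathsf{j}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\gr}{\mathsf{g}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\rc}{\mathrm{c}}
\newcommand{\rr}{\mathrm{r}}
\newcommand{\e}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
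\newcommand{\ip}[1]{\langle #1\rangle}

\title[Spacetime GMC between stochastic heat flows]{Conditional GMC between stochastic heat flows:\\ spacetime noise and increments of either sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Clark and Tsai proved that a path-space Gaussian Multiplicative Chaos (GMC) of strength $a\ge0$ over the polymer measure of the Stochastic Heat Flow SHF($\theta$) has the law of the polymer measure of SHF($\theta+a$). They left open the factorization identity needed to drive this GMC by a noise in spacetime. We prove the identity, and show that a single white noise, carried by a random Lebesgue-null subset of spacetime, turns the entire flow into SHF($\theta+a$). We then obtain an almost sure statement that holds for increments of either sign. Whenever two SHFs have jointly independent increments and a delta-Bose cross moment, each is such a GMC over a measurable function of the other. As applications, we show that the GMC is the only martingale coupling with independent increments, compute its reversal, and find the joint limit of mollified stochastic heat equations with correlated noises.
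\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

The critical two-dimensional Stochastic Heat Flow (SHF) with parameter $\theta\in\R$ is a continuous process $Z_{s,t}(\d x,\d y)$, $s\le t$, of positive measures on $\R^2\times\R^2$. It was constructed in \cite{CSZ23} as a limit of directed polymers and characterized axiomatically in \cite{Tsa24}. Each $Z_{s,t}$ is the endpoint marginal of a polymer measure $M_{[s,t]}=M^\theta_{[s,t]}$ on continuous paths \cite{CM24}. This paper is about how flows with different parameters are related.

The starting point is the theorem of Clark and Tsai \cite[Theorem~1.1]{CT25}. For an interval $I$ and $a\ge0$, take the Gaussian Multiplicative Chaos (GMC) with reference measure $M^\theta_I$ whose covariance is $a$ times the intersection local time of two paths. Then
\begin{equation}\label{e.CT}
\text{this GMC is equal in law to }M^{\theta+a}_I .
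\end{equation}
Their Gaussian field is built on path space, from the eigenfunctions of the covariance. As explained in \cite[Section~1.4]{CT25}, it should come from a white noise on a random Lebesgue-null subset of spacetime. This requires a factorization identity, which was proved for the diamond hierarchical lattice in \cite{Cla22}, used in \cite{Cla23}, and left open for the SHF. The statement \eqref{e.CT} has two further limitations: it is an identity in law, and it can only increase $\theta$. We address all three points.

We restrict the flows to the time interval $[0,1]$, which loses nothing by translation and scaling \cite[Corollary~1.6]{Tsa24}. Let $\I$ be the set of closed subintervals of $[0,1]$ with distinct dyadic endpoints. Put $\Gamma_I:=C(I,\R^2)$, let $\Gamma$ be the disjoint union of the $\Gamma_I$, $I\in\I$, and write $I(\gamma)$ for the domain of $\gamma\in\Gamma$. Fix $c_I>0$ with $\sum_{I}c_I=1$, and collect the polymer measures into one finite measure on $\Gamma$:
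\[
N:=\sum_{I\in\I}c_I\overline M_I,\qquad \overline M_{[s,t]}(\d\gamma):=e^{-|\gamma(s)|}M_{[s,t]}(\d\gamma).
\]
Let $\tau^{\gamma,\eta}$ be the intersection local time of $\gamma,\eta\in\Gamma$ on $I(\gamma)\cap I(\eta)$, recalled in Section~\ref{s.polymer}. Through $u\mapsto(u,\gamma(u))$ we regard it as a measure in the spacetime variable $z=(u,x)$. Define
\begin{equation}\label{e.defs}
\Lambda^\gamma:=\int N(\d\eta)\,\tau^{\gamma,\eta},\qquad
\nu:=\int N(\d\gamma)\,\Lambda^\gamma,\qquad
N(\d\gamma)\Lambda^\gamma(\d z)=\nu(\d z)\,\Theta^z(\d\gamma).
\end{equation}
The last identity defines $\Theta^z$, a probability measure on paths through $z$. The measure $\nu=\nu[Z]$ describes where polymers meet, and its null sets do not depend on the weights. The measure $\Lambda^\gamma$ is carried by the graph of $\gamma$.

Let $\psi_1,\psi_2,\ldots$ be an orthonormal basis of $L^2(\nu)$ that depends measurably on $Z$. Let $\xi_1,\xi_2,\ldots$ be iid centered Gaussians of variance $a$, independent of $Z$. Then $W(\psi):=\sum_i\xi_i\ip{\psi_i,\psi}_{L^2(\nu)}$ is a \textbf{white noise of strength $a$ on $\nu$}. We integrate it along paths by setting
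\begin{equation}\label{e.G}
\G_I(\d\gamma):=\lim_{n\to\infty}M_I(\d\gamma)\exp\sum_{i=1}^n\Big(\xi_i\,\Lambda^\gamma\psi_i-\frac a2(\Lambda^\gamma\psi_i)^2\Big),\qquad I\in\I .
\end{equation}
This is the analog of the construction in $1+1$ dimensions \cite{QRV22}, with $\nu$ in place of the Lebesgue measure and $\Lambda^\gamma$ in place of the occupation measure. Here is our first main result.

\begin{thm}\label{t.spacetime}
Let $Z$ be an SHF($\theta$) and let $a>0$.
\begin{enumerate}
\item\label{t.s1} Almost surely, $\nu$ is finite, nonzero, and singular with respect to the Lebesgue measure, and
\begin{equation}\label{e.factor}
N(\d\gamma)\,N(\d\eta)\,\tau^{\gamma,\eta}(\d z)=\nu(\d z)\,\Theta^z(\d\gamma)\,\Theta^z(\d\eta).
\end{equation}
\item\label{t.s2} The limits \eqref{e.G} exist, and $(\G_I)_{I\in\I}$ is equal in law to $(M^{\theta+a}_I)_{I\in\I}$. Hence the $\G_I$ are the polymer measures of an SHF($\theta+a$), which we denote by $\G[Z,W]$.
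\item\label{t.s3} The noise $W$ is a measurable function of $(Z,\G[Z,W])$.
\end{enumerate}
\end{thm}

For $a=0$ we set $\G[Z,W]:=Z$.

The second main result goes in the converse direction and allows any increment. Let $\F_I$ and $\F'_I$ be the sigma algebras generated by two flows $Z$ and $Z'$ within $I$. The flows have \textbf{jointly independent increments} if the $\F_I\vee\F'_I$ are independent over intervals with disjoint interiors. Write $Q^\phi_t$ for the two-particle delta-Bose kernel \eqref{e.Q}, which is the second moment of SHF($\phi$). For $\theta,\theta',\phi\in\R$, call $(Z,Z')$ a \textbf{$(\theta,\theta';\phi)$-pair} if $Z$ is an SHF($\theta$), $Z'$ is an SHF($\theta'$), they have jointly independent increments, and
\begin{equation}\label{e.cross}
\E\,Z_{s,t}\otimes Z'_{s,t}=\d\bx\,\d\by\;Q^{\phi}_{t-s}(\bx,\by),\qquad [s,t]\in\I .
\end{equation}

\begin{thm}\label{t.all}
\leavevmode
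\begin{enumerate}
\item\label{t.a1} For all $\theta,\hat\theta\in\R$ there is a measurable map $T_{\theta,\hat\theta}$ with the following properties. If $Z$ is an SHF($\theta$), then $(Z,T_{\theta,\hat\theta}Z)$ is a $(\theta,\hat\theta;\frac{\theta+\hat\theta}2)$-pair, and its two flows generate the same sigma algebra within each $I\in\I$. Almost surely, $T_{\theta,\theta}Z=Z$ and $T_{\hat\theta,\theta'}T_{\theta,\hat\theta}Z=T_{\theta,\theta'}Z$.
\item\label{t.a2} A $(\theta,\theta';\phi)$-pair exists if and only if $a:=\theta+\theta'-2\phi\ge0$, and its law is unique. Given any such pair, put $\hat Z:=T_{\theta,\theta'-a}Z$. On the same probability space there is a unique white noise $W$ of strength $a$ on $\nu[\hat Z]$ such that
\begin{equation}\label{e.as}
Z'=\G[\hat Z,W]\quad\text{almost surely.}
\end{equation}
\item\label{t.a3} In every such pair, $\nu[Z]$ and $\nu[Z']$ are almost surely mutually absolutely continuous.
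\end{enumerate}
\end{thm}

No order between $\theta$ and $\theta'$ is assumed. Part~\eqref{t.a1} says that the SHFs with different parameters all generate the same noise. Part~\eqref{t.a3} says that the same random set carries the white noise at every parameter. Condition \eqref{e.cross} is necessary for \eqref{e.as}. It cannot be dropped, as one sees by taking $Z'$ to be a spatial translate of $Z$. It holds automatically in both applications below.

\subsection{Applications}
The first application characterizes the coupling of \cite{CT25} and runs it backward.

\begin{cor}\label{c.mart}
Let $Z$ be an SHF($\theta$) and $Z'$ an SHF($\theta'$) with jointly independent increments, and suppose that $\E[Z'_{s,t}\,|\,Z]=Z_{s,t}$ for all $[s,t]\in\I$. Then $a:=\theta'-\theta\ge0$, and there are white noises $W,W'$ of strength $a$ such that, almost surely,
\[
Z'=\G[Z,W],\qquad Z=\G[T_{\theta+a,\theta-a}Z',W'].
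\]
\end{cor}

Thus a GMC step of size $a$ is reversed by lowering the parameter deterministically by $2a$ and then taking another GMC step of size $a$.

For the second application, let $\zeta_\e$ be a spacetime white noise $\zeta$ mollified in space at scale $\e$ by a smooth, compactly supported probability density. Let $Z^{\theta,\e}[\zeta]$ be the fundamental solution of
\[
\partial_t\mathsf Z=\tfrac12\Delta\mathsf Z+\sqrt{\beta_\e(\theta)}\,\zeta_\e\,\mathsf Z,\qquad
\beta_\e(\theta):=\frac{2\pi}{|\log\e|}+\frac{\pi(\theta+c_0)}{|\log\e|^2}.
\]
For an explicit $c_0$ depending on the mollifier, $Z^{\theta,\e}[\zeta]$ converges in law to SHF($\theta$) as a continuous process \cite[Proposition~1.5]{Tsa24}.

\begin{cor}\label{c.limit}
Let $\theta,\theta'\in\R$ and $a\ge0$. Let $\zeta,\zeta'$ be jointly Gaussian white noises with correlation coefficient $1-(a+o(1))/(4|\log\e|)$. Then $(Z^{\theta,\e}[\zeta],Z^{\theta',\e}[\zeta'])$ converges in law to $(Z,\G[T_{\theta,\theta'-a}Z,W])$, where $Z$ is an SHF($\theta$) and $W$ has strength $a$.
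\end{cor}

With $a=0$, this shows that $T_{\theta,\theta'}$ changes the temperature in a fixed environment. With $\theta=\theta'$, it describes the effect of resampling the environment at the critical rate.

\subsection{Ideas and related work}
To prove \eqref{e.factor}, we sample $z$ from $\nu$ and forget the flow in a short time window around $z$. Averaged over the window, two paths that meet at $z$ are close in total variation to two independent Brownian bridges pinned at $z$. The reason is that the renewal function of the meetings is slowly varying. The factorization then follows by martingale convergence as the window shrinks. Erasing the disorder in a short window is a device from \cite{CM24}; see also \cite{BCC26}. The measure $\nu$ is the analog of the intersection measure in \cite{Cla22}.

Theorem~\ref{t.spacetime}\eqref{t.s2} uses \eqref{e.CT} as an input. Because \eqref{e.factor} covers paths over different intervals, the consistency between intervals reduces to a second moment identity.

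The uniqueness in Theorem~\ref{t.all} adapts the Lindeberg argument of \cite{Tsa24} to two flows. The maps $T_{\theta,\hat\theta}$ come from the spectral decomposition of a noise \cite{Tsi04}, a point of view applied to the SHF in \cite{GT25}. The spectral set is the set of meeting times. Changing the temperature multiplies by an exponential of the local time of this set, and we show that the set determines its local time. The underlying renewal structure is from \cite{CSZ19,CM23}. The overall picture resembles near-critical and dynamical percolation \cite{GPS18}, with $\nu$ in the role of the pivotal measure.

Recent work on the SHF treats noise sensitivity \cite{CD25}, universality \cite{DHP26}, moment comparison \cite{LX26}, and the logarithm of the flow \cite{BCC26}. To our knowledge, none of it contains \eqref{e.factor} or Theorem~\ref{t.all}. Our singularity statement concerns the set that carries the noise. We make no claim about the union of the graphs of the polymer paths, which is the subject of a separate conjecture in \cite{CT25}.

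\subsection*{Outline}
Section~\ref{s.tools} collects the quoted results and a few tools. Section~\ref{s.factor} proves the factorization, and Section~\ref{s.gmc} completes the proof of Theorem~\ref{t.spacetime}. Section~\ref{s.pairs} proves Theorem~\ref{t.all} and the corollaries. One moment estimate is deferred to Appendix~\ref{s.app}.

\section{Background and tools}\label{s.tools}

Write $\hk_t$ for the heat kernel on $\R^2$, $P_t$ for its semigroup, and $Z_{s,t}(f,g):=Z_{s,t}\,f\otimes g$. For $\bx=(x_1,x_2)\in\R^4$ put $x_\rc:=(x_1+x_2)/2$ and $x_\rr:=x_1-x_2$. For a degenerate interval, $M_{[c,c]}$ is the Lebesgue measure. Constants $C$ may depend on the parameters and the test functions. Sigma algebras are completed. A \textbf{block of level $m$} is an interval $[(k-1)2^{-m},k2^{-m}]\subset[0,1]$. A \textbf{gap set} $E$ is a finite union of intervals in $\I$, and $\F_{E^c}$ is generated by the $\F_J$ such that the interior of $J$ misses $E$.

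\subsection{Polymer measure, intersection local time}\label{s.polymer}
We use the following known facts.

\smallskip
\noindent(A) \cite{CM24}, \cite[Proposition~2.1]{CT25}. The $\F_I$ are independent over intervals with disjoint interiors. The measure $M_I$ is $\F_I$-measurable, and its mean is the Wiener measure started from the Lebesgue measure. For a gap set $E$, the measure $M_I^E:=\E[M_I\,|\,\F_{E^c}]$ is obtained by gluing. Namely, one takes the product of the $M_J$ over the components $J$ of $\overline{I\setminus E}$ and fills the gaps with unnormalized Brownian bridges, or with Brownian motions at the two ends of $I$.

\smallskip
\noindent(B) \cite{GQT21}, \cite[Sections~3.1--3.2]{CT25}. The measure $\Q^\theta_I:=\E M_I^{\otimes2}$ is Markov. Its finite-dimensional densities are products of the kernels
\begin{equation}\label{e.Q}
\begin{gathered}
Q^\theta_t(\bx,\by)=\hk_{t/2}(x_\rc-y_\rc)\,q_t(x_\rr,y_\rr),\\
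q_t(x,y)=\hk_{2t}(x-y)+4\pi\int_{u+u'+u''=t}\hk_{2u}(x)\,\jf(u')\,\hk_{2u''}(y),
\end{gathered}
\end{equation}
where $\jf(t):=\int_0^\infty\d v\,e^{\theta v}t^{v-1}/\Gamma(v)$. For $t\le1$,
\begin{equation}\label{e.j}
\jf(t)\le Ct^{-1}\log^{-2}(e/t),\qquad \bar\jf(t):=\int_0^t\jf\le C/\log(e/t).
\end{equation}

\smallskip
\noindent(C) \cite{CM23}, \cite[Section~2.2]{CT25}. Under $\Q^\theta_I$, the measures $\e^{-2}|\log\e|^{-2}1_{|\gamma(u)-\eta(u)|\le\e}\,\d u$ converge locally in measure to an atomless measure $\tau^{\gamma,\eta}$. Moreover,
\begin{equation}\label{e.tilt}
\Q_I^{\theta+b}=e^{b\tau(I)}\,\Q^\theta_I,\qquad b\in\R .
\end{equation}
For the endpoint marginals, \eqref{e.tilt} is \cite[Lemma~3.3 and the proof of Proposition~3.1]{CT25}, and the Markov property extends it to paths.

\smallskip
We fix a version of $\tau$ by taking the limit along one sequence $\e\to0$ that works for all $I\in\I$. This version depends only on $\gamma-\eta$ and is carried by $\{u:\gamma(u)=\eta(u)\}$. By \eqref{e.tilt} it serves for all $\theta$. We write $\tau(A)$ for the mass of a set $A$ of times, and $|\tau|$ for the total mass. By (A), the measure $\E M_I\otimes M_{I'}$ follows $\Q$ on $I\cap I'$ and is Brownian elsewhere. Hence $\tau$ is defined $N^{\otimes2}$-almost everywhere.

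Letting $b\to-\infty$ in \eqref{e.tilt} shows that $1_{\tau(I)=0}\Q_I$ is the product of two Wiener measures. Together with (A), this gives
\begin{equation}\label{e.gap}
\E (M^E_I)^{\otimes2}=1_{\tau(E)=0}\,\Q_I,\qquad
\E\big(M_IF-M^E_IF\big)^2=\Q_I\big[F^{\otimes2};\tau(E)>0\big].
\end{equation}
Here $F$ is bounded with bounded support, or is of the form $f(\gamma(s))g(\gamma(t))$ with $f,g\in C_c(\R^2)$ and $I=[s,t]$. The two paths are almost everywhere apart at any given time, so the last expression tends to $0$ when $E$ decreases to a finite set. In particular $\F_{[s,t]}=\F_{[s,u]}\vee\F_{[u,t]}$.

Put $\LL(x):=1+\log_+(1/|x|)$. For $t\le1$ and $0\le f_1,f_2\le Ce^{-|\cdot|}$, it follows from \eqref{e.Q}--\eqref{e.j} that
\begin{equation}\label{e.L}
\ip{\hk_{2t},\LL}\le C\log(e/t),\qquad Q_t1\le C\LL(x_\rr),\qquad Q_t(f_1\otimes f_2)\le Ce^{-2|x_\rc|}\LL(x_\rr).
\end{equation}
With \eqref{e.tilt}, these bounds give
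\begin{equation}\label{e.exp}
\E\,N^{\otimes2}\big[e^{b|\tau|}\big]<\infty\quad\text{for all }b.
\end{equation}

Disintegrate $\Q_J$ over the endpoints as $\int\d\bx\,\d\by\,\Q_J^{\bx,\by}$. For $J=[c,d]$, write $\gamma_-,\gamma_0,\gamma_+$ for the parts of a path before, during, and after $J$.

\begin{lem}\label{l.cond}
Let $I=[s,t]$, $I'=[s',t']$, and $J=[c,d]\subset I\cap I'$ be in $\I$. Then
\begin{multline*}
\E\big[M_I(\d\gamma)M_{I'}(\d\eta)\,\big|\,\F_{J^c}\big]\\
=M_{[s,c]}(\d\gamma_-)M_{[s',c]}(\d\eta_-)\;\Q_J^{\bx,\by}(\d\gamma_0,\d\eta_0)\;M_{[d,t]}(\d\gamma_+)M_{[d,t']}(\d\eta_+),
\end{multline*}
where $\bx=(\gamma_-(c),\eta_-(c))$ and $\by=(\gamma_+(d),\eta_+(d))$.
\end{lem}

\begin{proof}
Let $E=[c,c+r]\cup[d-r,d]$ with $r$ dyadic. By (A), the formula holds for $M_I^E\otimes M_{I'}^E$ with $\Q_J$ replaced by $1_{\tau(E)=0}\Q_J$. Test against $F\otimes F'\ge0$ and let $r\to0$. The left side converges in $L^1$ by \eqref{e.gap}, and the right side converges monotonically.
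\end{proof}

The next lemma says that no short interval has much influence on the flow. Fourth moment bounds of this kind underlie \cite{Tsa24}. We give a proof of the form we need in Appendix~\ref{s.app}.

\begin{lem}\label{l.infl}
Let $X=Z_I(f,g)$ with $I\in\I$ and $0\le f,g\in C_c(\R^2)$. Then, as $m\to\infty$,
\[
\sum_{J\text{ of level }m}\E\big|X-\E[X\,|\,\F_{J^c}]\big|^3\longrightarrow0 .
\]
\end{lem}

\subsection{Renewal structure}
By \eqref{e.Q}, under $\Q_I$ the center of mass is a Brownian motion of variance $t/2$. It is independent of the difference $\gamma-\eta$, whose bridge measures we denote by $\mathbf q_I^{x,y}$. Put
\[
\hh_r:=\int_0^r\d v\,\jf(v)\,\hk_{2(r-v)},\qquad \HH_r(\bx):=\hk_{r/2}(x_\rc)\,\hh_r(x_\rr).
\]

\begin{lem}\label{l.renewal}
Let $I=[s,t]$. On $\{u_1<\cdots<u_n\}$, the measure $\mathbf q^{x,y}_I[\tau^{\otimes n}]$ has density
\begin{equation}\label{e.mom}
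4\pi\,\hh_{u_1-s}(x)\,\jf(u_2-u_1)\cdots\jf(u_n-u_{n-1})\,\hh_{t-u_n}(y).
\end{equation}
Consequently, with $\bx-x:=(x_1-x,x_2-x)$,
\begin{equation}\label{e.campbell}
\Q^{\bx,\by}_I\big[\tau(\d u,\d x)\big]=4\pi\,\HH_{u-s}(\bx-x)\,\HH_{t-u}(\by-x)\,\d u\,\d x .
\end{equation}
\end{lem}

\begin{proof}
Denote Laplace transforms in time by hats, for large $\lambda,\mu$, and let $\gr_\lambda$ be the transform of $\hk_{2t}$. We have
\[
\hat\jf(\lambda)=\frac1{\log\lambda-\theta},\qquad \hat\hh_\lambda=\hat\jf(\lambda)\gr_\lambda,\qquad
\hat q_\lambda(x,y)=\gr_\lambda(x-y)+4\pi\hat\jf(\lambda)\gr_\lambda(x)\gr_\lambda(y),
\]
\[
\gr_\lambda*\gr_\mu=\frac{\gr_\mu-\gr_\lambda}{\lambda-\mu},\qquad
4\pi\ip{\gr_\lambda,\gr_\mu}=\frac{\log\lambda-\log\mu}{\lambda-\mu}=\frac{1/\hat\jf(\lambda)-1/\hat\jf(\mu)}{\lambda-\mu}.
\]
It follows that $\partial_\theta\hat q_\lambda=4\pi\hat\hh_\lambda\otimes\hat\hh_\lambda$, and that
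\[
\hat q_\mu\hat\hh_\lambda=\frac{\hat\hh_\mu-\hat\hh_\lambda}{\lambda-\mu},\qquad
4\pi\ip{\hat\hh_\lambda,\hat\hh_\mu}=\frac{\hat\jf(\mu)-\hat\jf(\lambda)}{\lambda-\mu}.
\]
Inverting the transforms, and using the continuity of $r\mapsto\hh_r\in L^2$ and of the semigroup $q$, we get
\[
\partial_\theta q_r=4\pi\int_0^r\d u\,\hh_u\otimes\hh_{r-u},\qquad q_{r'}\hh_r=\hh_{r+r'},\qquad 4\pi\ip{\hh_r,\hh_{r'}}=\jf(r+r').
\]
Take disjoint $J_1,\ldots,J_n\in\I$ inside $I$. By \eqref{e.tilt} and the Markov property, $\mathbf q_I[\tau(J_1)\cdots\tau(J_n)]$ is the composition of the kernels $\partial_\theta q$ over the $J_i$ and the kernels $q$ over the rest of $I$. The three identities turn this into the integral of \eqref{e.mom} over $J_1\times\cdots\times J_n$. Finally, \eqref{e.campbell} is the case $n=1$, because the paths meet at their center of mass.
\end{proof}

\begin{lem}\label{l.support}
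Under $\Q_I$, the total mass $\tau(I)$ is almost everywhere equal to a measurable function of the indicators $1_{\tau(J)>0}$, where $J$ ranges over the blocks in $I$.
\end{lem}

\begin{proof}
Let $I=[s,t]$, take $0\le f,g\in C_c(\R^2)$, and consider the finite measure $\int\d x\,\d y\,f(x)g(y)\,\mathbf q_I^{x,y}$. Let $\sigma$ be the gamma subordinator, so that $\sigma_v$ has density $r^{v-1}e^{-r}/\Gamma(v)$. Sample $(u_0,v,\sigma)$ from the finite measure
\[
4\pi\,\ip{f,\hk_{2(u_0-s)}}\,e^{\theta v+\sigma_v}\,\ip{g,\hk_{2(t-u_0-\sigma_v)}}\,1_{s<u_0<u_0+\sigma_v<t}\;\d u_0\,\d v\,\operatorname{Law}(\d\sigma),
\]
and set $\tilde\tau:=\int_0^v\d w\,\delta_{u_0+\sigma_w}$. In the $n$th moment measure of $\tilde\tau$, each of the $n+1$ independent increments of $\sigma$ contributes a factor $\jf$. The result is \eqref{e.mom} integrated against $f\otimes g$. Both $\tau$ and $\tilde\tau$ are atomless, and $\tau(I)$ has all exponential moments by \eqref{e.tilt}. Therefore $\tau$ and $\tilde\tau$ have the same law away from the zero measure.

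The bounded gaps in the support of $\tilde\tau$ are the jumps of $\sigma$ on $[0,v]$. Since $\sigma$ has L\'evy measure $r^{-1}e^{-r}\d r$, the law of large numbers gives
\[
\tau(I)=\lim_{\e\to0}\frac{\#\{\text{bounded gaps of }\operatorname{supp}\tau\text{ longer than }\e\}}{\log(1/\e)}\quad\text{almost everywhere.}
\]
The support is determined by the stated indicators.
\end{proof}

\subsection{GMCs}\label{s.gmcfacts}
We use the following facts from \cite{Kah85,Sha16}, as stated in \cite[Section~2.3]{CT25}. Let $\mu$ be a finite measure on a Polish space and $\mathcal H$ a separable Hilbert space. Let $Y:\mathcal H\to L^2(\mu)$ be bounded, and suppose that $YY^*$ has a kernel $\mathsf k\ge0$ with $\mu^{\otimes2}e^{b\mathsf k}<\infty$ for all $b$. Let $W$ be a centered Gaussian family indexed by $\mathcal H$ with covariance $a\ip{\cdot,\cdot}$, and write $\EE$ for its expectation. For an orthonormal basis $(\psi_i)$, put $\xi_i=W(\psi_i)$ and
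\begin{equation}\label{e.en}
e_n:=\exp\sum_{i\le n}\big(\xi_iY\psi_i-\tfrac a2(Y\psi_i)^2\big).
\end{equation}
Tested against bounded functions, $e_n\mu$ is an $L^2$-bounded martingale. Its limit $\G$ does not depend on the basis, and the law of $\G$ depends only on $(\mu,\mathsf k,a)$. Adding $r$ to $\xi_i$ multiplies $\G$ by $e^{rY\psi_i}$. The moments are
\begin{equation}\label{e.kahane}
\EE\,\G^{\otimes n}=\exp\Big(a\sum_{i<j}\mathsf k(\gamma_i,\gamma_j)\Big)\,\mu^{\otimes n}.
\end{equation}
By \eqref{e.en}, the first Wiener chaos of $\G F$ is $W(Y^*F)$.

\section{Factorization, proof of Theorem~\ref{t.spacetime}(\ref{t.s1})}\label{s.factor}

The measure $\nu$ is finite by \eqref{e.exp}. It is nonzero because $\overline M_I^{\otimes2}[\,|\tau|\,]>0$ almost surely \cite[Section~6.2]{CT25}. For the remaining claims we use the finite measure
\[
\P^*(\d\omega,\d z,\d\gamma,\d\eta):=\P(\d\omega)\,N(\d\gamma)\,N(\d\eta)\,\tau^{\gamma,\eta}(\d z).
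\]
The identity \eqref{e.factor} says that, under $\P^*$, the paths $\gamma$ and $\eta$ are conditionally independent given $(\omega,z)$.

Almost every $z=(u,x)$ has a non-dyadic time, since $\tau$ is atomless. Let $J_m(u)=[c,d]$ be the block of level $m$ that contains $u$. Let $\K_m$ be the sigma algebra generated by $z$ and the events $\{J_m(u)=J\}\cap B$ with $B\in\F_{J^c}$. It increases with $m$. If $J_m(u)\subset I(\gamma)$, let $\gamma^m$ be $\gamma$ with its part over $J_m(u)$ replaced by a straight segment. Otherwise let $\gamma^m:=\gamma$.

Define a $\K_m$-measurable measure on $\Gamma$ by
\[
\Pi^z_m:=\sum_{I=[s,t]\supset[c,d]}c_I\,\overline M_{[s,c]}(\d\gamma_-)\,\hk_{u-c}(\gamma_-(c)-x)\,\hk_{d-u}(x-\gamma_+(d))\,M_{[d,t]}(\d\gamma_+),
\]
where $\gamma_-$ and $\gamma_+$ are joined by a straight segment. Put $\rho_m(z):=\Pi^z_m1$ and $\kappa_m(u):=4\pi\,\bar\jf(u-c)\,\bar\jf(d-u)$. By (A) and \eqref{e.j},
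\begin{equation}\label{e.rho}
\E\int\d z\,\rho_m(z)\le C,\qquad \kappa_m\le Cm^{-2}.
\end{equation}

\begin{lem}\label{l.tv}
On $\K_m\otimes\operatorname{Borel}(\Gamma^2)$, the total variation distance $\e_m$ between the law of $(\omega,z,\gamma^m,\eta^m)$ under $\P^*$ and the measure
\[
\P(\d\omega)\,\d z\,\kappa_m(u)\,\Pi^z_m\otimes\Pi^z_m
\]
tends to $0$ as $m\to\infty$.
\end{lem}

\begin{proof}
The event $\{J_m(u)\subset I(\gamma)\cap I(\eta)\}$ increases to a set of full measure, so we may restrict $\P^*$ to it. By Lemma~\ref{l.cond} and \eqref{e.campbell}, the restricted law is $\P(\d\omega)\,\d z$ times
\[
\sum_{I,I'\supset[c,d]}c_Ic_{I'}\,\big(\overline M_{[s,c]}\otimes\overline M_{[s',c]}\big)\;4\pi\,\HH_{u-c}(\bx-x)\,\HH_{d-u}(\by-x)\;\big(M_{[d,t]}\otimes M_{[d,t']}\big).
\]
Put $\tilde\hh_r:=\bar\jf(r)\,\hk_{2r}$. Since $\hk_{r/2}(x_\rc)\hk_{2r}(x_\rr)=\hk_r(x_1)\hk_r(x_2)$, replacing $\hh$ with $\tilde\hh$ in both factors $\HH$ gives exactly the measure in the lemma.

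The polymer measures before $c$ are independent of those after $d$. By \eqref{e.L}, their mean densities at $\bx$ and $\by$ are at most $Ce^{-2|x_\rc|}\LL(x_\rr)$ and $C\LL(y_\rr)$, uniformly in $I,I',c,d$. After integrating over $x_\rc,y_\rc$ and $z$, the replacement therefore costs at most
\[
C\sup_{r,r'\le2^{-m}}\big\langle\,|\hh_r\otimes\hh_{r'}-\tilde\hh_r\otimes\tilde\hh_{r'}|\,,\,\LL\otimes\LL\big\rangle .
\]
By \eqref{e.j} and \eqref{e.L}, $\ip{\tilde\hh_r,\LL}\le C$. It remains to bound
\[
\ip{|\hh_r-\tilde\hh_r|,\LL}\le\int_0^r\d v\,\jf(v)\,\big\langle|\hk_{2(r-v)}-\hk_{2r}|,\LL\big\rangle .
\]
For $v\le r/2$ we have $|\hk_{2(r-v)}-\hk_{2r}|\le C(v/r)\hk_{4r}$, so the bracket is at most $C(v/r)\log(e/r)$. For $v>r/2$ the bracket is at most $C\log(e/(r-v))$, while $\jf(v)\le Cr^{-1}\log^{-2}(e/r)$. Each range contributes at most $C/\log(e/r)$. The total cost is thus at most $C/m$.
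\end{proof}

\begin{lem}\label{l.generate}
Up to $\P^*$-null sets, $\bigvee_m\K_m$ is the sigma algebra generated by $(\omega,z)$.
\end{lem}

\begin{proof}
The flow is determined by countably many variables $X$ of the kind in Lemma~\ref{l.infl}. For each of them, let $X_m$ be equal to $\E[X\,|\,\F_{J^c}]$ on $\{J_m(u)=J\}$. This variable is $\K_m$-measurable. By Lemma~\ref{l.infl}, $\sup_u|X_m-X|\to0$ in $\P$-probability. The $\omega$-marginal of $\P^*$ is finite and absolutely continuous with respect to $\P$. Hence $X_m\to X$ in $\P^*$-measure.
\end{proof}

We now prove \eqref{e.factor}. Let $\pi_m:=\Pi^z_m/\rho_m(z)$, and let $\pi_m$ be any fixed probability measure when $\rho_m(z)\notin(0,\infty)$. Take continuous $F,F'$ on $\Gamma$ bounded by $1$. By Lemma~\ref{l.tv}, for every $\K_m$-measurable $h$ with $|h|\le1$,
\[
\Big|\P^*\Big[h\,\big(F(\gamma^m)F'(\eta^m)-\pi_mF\cdot\pi_mF'\big)\Big]\Big|\le C\e_m .
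\]
Also, $\gamma^m\to\gamma$ and $\eta^m\to\eta$ uniformly. Therefore
\[
\P^*\big[F(\gamma)F'(\eta)\,\big|\,\K_m\big]-\pi_mF\cdot\pi_mF'\longrightarrow0\quad\text{in }L^1(\P^*).
\]
By martingale convergence and Lemma~\ref{l.generate}, the first term tends to $\P^*[F(\gamma)F'(\eta)\,|\,\omega,z]$. Taking $F'=1$ shows that $\pi_mF\to\Theta^zF$. Hence
\[
\P^*\big[F(\gamma)F'(\eta)\,\big|\,\omega,z\big]=\Theta^zF\cdot\Theta^zF'.
\]
Letting $F,F'$ range over a countable determining class proves \eqref{e.factor}.

For the singularity, put $B_m:=\{(\omega,z):\rho_m(z)>m\}\in\K_m$. By \eqref{e.rho} and Lemma~\ref{l.tv},
\[
(\P\otimes\d z)(B_m)\le\frac Cm,\qquad
\P^*(B_m^c)\le C\e_m+\E\int\d z\,\kappa_m\rho_m^2\,1_{\rho_m\le m}\le C\e_m+\frac Cm .
\]
Thus $\P(\d\omega)\nu(\d z)$ and $\P(\d\omega)\,\d z$ are mutually singular. By Fubini's theorem, $\nu$ is almost surely singular with respect to $\d z$. \qed

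\section{Spacetime GMC, proof of Theorem~\ref{t.spacetime}(\ref{t.s2})--(\ref{t.s3})}\label{s.gmc}

\subsection{Construction and law}\label{s.law}
Condition on $Z$ and put $(Y\psi)(\gamma):=\Lambda^\gamma\psi$. For $F,F',\psi\ge0$, the identities \eqref{e.defs} and \eqref{e.factor} give
\[
N[F\cdot Y\psi]=\int\nu(\d z)\,\psi(z)\,\Theta^zF,\qquad
\int\nu(\d z)\,\Theta^zF\cdot\Theta^zF'=N^{\otimes2}\big[\,|\tau|\,F\otimes F'\big].
\]
By \eqref{e.exp}, $|\tau|\in L^2(N^{\otimes2})$. It follows that $Y:L^2(\nu)\to L^2(N)$ is bounded, that $Y^*F(z)=\Theta^zF$, and that $YY^*$ has kernel $|\tau|$.

Section~\ref{s.gmcfacts} now gives a GMC $N'$ over $N$. Its restriction to $\Gamma_I$, divided by the weight $c_Ie^{-|\gamma(\min I)|}$, is the limit $\G_I$ in \eqref{e.G}. The law of a GMC depends only on its reference measure and covariance. Hence \eqref{e.CT} shows that each $\G_I$ is equal in law to $M_I^{\theta+a}$.

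For $J\in\I$, let $\F'_J$ be generated by the $\G_I$ with $I\subset J$. If $I(\gamma)\subset J$, then $\Lambda^\gamma$ is carried by $J\times\R^2$. Choosing an adapted basis, we see that these $\G_I$ are functions of $Z$ and of the restriction $W|_J$ of $W$ to $J\times\R^2$. Since $\nu$ charges no time slice, the $\F'_J$ for intervals with disjoint interiors are conditionally independent given $Z$. Moreover, the conditional law of $(\G_I)_{I\subset J}$ depends only on $(M_I)_{I\subset J}$. Therefore
\begin{equation}\label{e.indep}
\text{the }\F_J\vee\F'_J\text{ are independent over intervals with disjoint interiors.}
\end{equation}

Next we check consistency between intervals. Let $E$ be a gap set and let $J_1,\ldots,J_l$ be the components of $\overline{I\setminus E}$. Let $\G^E_I$ be obtained by gluing $\G_{J_1},\ldots,\G_{J_l}$ as in (A). Take $F$ bounded with bounded support. Paths over different $J_i$ do not meet, so \eqref{e.kahane} with $n=l+1$ gives
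\[
\EE\big[\G_IF\cdot\G^E_IF\big]=(M_I\otimes M_I^E)\big[F^{\otimes2}e^{a\tau(I\setminus E)}\big].
\]
Taking $\E[\,\cdot\,|\,\F_{E^c}]$ replaces $M_I$ with $M^E_I$. By \eqref{e.gap} and \eqref{e.tilt}, the full expectation is then $\Q_I^{\theta+a}[F^{\otimes2};\tau(E)=0]$.

By \eqref{e.indep} and the laws of the $\G_{J_i}$, the measure $\G^E_I$ is equal in law to $(M_I^{\theta+a})^E$. So the second moment of $\G_I^EF$ has that same value. The second moment of $\G_IF$ is $\Q_I^{\theta+a}[F^{\otimes2}]$. Hence
\begin{equation}\label{e.consistent}
\E\,\EE\big(\G_IF-\G_I^EF\big)^2=\Q_I^{\theta+a}\big[F^{\otimes2};\tau(E)>0\big].
\end{equation}

Fix $m$, and let $E$ be the $r$-neighborhood of $2^{-m}\mathbb Z$ in $[0,1]$, with $r$ small and dyadic. Let $I$ range over the intervals with endpoints in $2^{-m}\mathbb Z$. The $\G^E_I$ are fixed functions of the $\G_J$, where $J$ ranges over the components of $\overline{[0,1]\setminus E}$. These $\G_J$ are independent and have the laws of the $M_J^{\theta+a}$. Thus $(\G_I^E)_I$ is equal in law to $((M_I^{\theta+a})^E)_I$. Letting $r\to0$ and using \eqref{e.gap} and \eqref{e.consistent} proves Part~\eqref{t.s2}. \qed

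\subsection{Recovering the noise}
Let $\mathscr A$ be generated by $Z$ and $\G[Z,W]$. Take a bounded measurable $F$ on $\Gamma$, put $X:=N'F$, and let $J_1,\ldots,J_{2^m}$ be the blocks of level $m$. By Part~\eqref{t.s2}, $X$ is measurable with respect to $\bigvee_k\F'_{J_k}$. Given $Z$, the noises $W|_{J_k}$ are independent, and $\F'_{J_k}$ is determined by $W|_{J_k}$. Hence
\[
\Delta_k:=\EE\big[X\,\big|\,W|_{J_k}\big]-\EE X=\EE\big[X\,\big|\,\F'_{J_k}\big]-\EE X
\]
is $\mathscr A$-measurable.

Fix $J\in\I$ and let $m$ be large. The sum $\sum_{J_k\subset J}\Delta_k$ is obtained from $X-\EE X$ by restricting its $n$th chaos kernel, for each $n\ge1$, to $\bigcup_{J_k\subset J}(J_k\times\R^2)^n$. For $n\ge2$, these sets decrease to a $\nu^{\otimes n}$-null set as $m\to\infty$. So the sum converges to $W(1_JY^*F)$, which is therefore $\mathscr A$-measurable.

Now take $\chi\in C_c(\R^2)$ and put $F_k(\gamma):=\chi(\gamma(\min J_k))\,1_{J_k\subset I(\gamma)}$. For $\nu$-almost every $z=(u,x)$, the probability measure $\Theta^z$ is carried by paths with $\gamma(u)=x$ and with $u$ in the interior of $I(\gamma)$. By bounded convergence,
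\[
\sum_{J_k\subset J}1_{J_k}(u)\,\Theta^zF_k\longrightarrow1_J(u)\chi(x)\quad\text{in }L^2(\nu).
\]
Thus $W(1_J\otimes\chi)$ is $\mathscr A$-measurable. A countable family of such functions spans a dense subspace of $L^2(\nu)$. This proves Part~\eqref{t.s3}. \qed

\subsection{Invariance of the measure class}
The following lemma is needed for Theorem~\ref{t.all}\eqref{t.a3}.

\begin{lem}\label{l.class}
Almost surely, $\nu':=\nu[\G[Z,W]]$ and $\nu$ are mutually absolutely continuous.
\end{lem}

\begin{proof}
Condition on $Z$. For Borel sets $B$ of spacetime, $\nu'(B)=N'^{\otimes2}[\tau(B)]$. Take $e_n$ from \eqref{e.en} and put $\mathsf k_n:=\sum_{i\le n}Y\psi_i\otimes Y\psi_i$. Then $\EE(e_nN)^{\otimes2}=e^{a\mathsf k_n}N^{\otimes2}$. The martingale property at strength $2a$ gives $N^{\otimes2}e^{2a\mathsf k_n}\le N^{\otimes2}e^{2a|\tau|}$. By the Cauchy--Schwarz inequality,
\[
\EE\big|(e_nN)^{\otimes2}H\big|\le C\|H\|_{L^2(N^{\otimes2})}
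\]
uniformly in $n$, and the same bound holds for $N'^{\otimes2}H$. Hence the $L^1$ convergence $(e_nN)^{\otimes2}H\to N'^{\otimes2}H$ extends from products of bounded functions to all $H\in L^2(N^{\otimes2})$.

Take $H=\tau(B)$. By \eqref{e.factor},
\[
(e_nN)^{\otimes2}[\tau(B)]=\int_B\nu(\d z)\,(\Theta^ze_n)^2 .
\]
So the mean-one martingale $\Theta^ze_n$ is bounded in $L^2$ of $\nu\otimes\operatorname{Law}(\xi)$. It converges there to some $D(z,\xi)$ with $\EE D(z,\cdot)=1$, and $\nu'=D^2\nu$.

Shifting one $\xi_i$ multiplies $N'$ by a positive finite function, so it preserves the null sets of $\nu'$. Hence, for $\nu$-almost every $z$, the event $\{D(z,\cdot)=0\}$ is invariant, up to null sets, under rational shifts of each $\xi_i$. By the Gaussian zero-one law \cite[Section~2.5]{Bog98}, its probability is $0$ or $1$. It is $0$ because $\EE D(z,\cdot)=1$.
\end{proof}

\section{Pairs of flows, proof of Theorem~\ref{t.all} and the corollaries}\label{s.pairs}

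\subsection{Uniqueness and existence}

\begin{prop}\label{p.unique}
Any two $(\theta,\theta';\phi)$-pairs are equal in law.
\end{prop}

\begin{proof}
Take the two pairs $(Z^1,Z^2)$ and $(\tilde Z^1,\tilde Z^2)$ to be independent, and put $t_k:=k2^{-m}$. An SHF is a measurable function of its restrictions to $[0,t_k]$ and $[t_k,1]$, and these restrictions are independent. So for $i=1,2$ there is an SHF $Z^{i,k}$ that agrees with $Z^i$ on $[0,t_k]$ and with $\tilde Z^i$ on $[t_k,1]$.

Fix finitely many $i_l\in\{1,2\}$, $I_l\in\I$, and $0\le f_l,g_l\in C_c(\R^2)$, and put $X^k_l:=Z^{i_l,k}_{I_l}(f_l,g_l)$. Take $m$ so large that each $I_l$ is a union of blocks of level $m$. We compare the vectors $X^k$ and $X^{k-1}$. Let $J:=[t_{k-1},t_k]$, and let $\mathscr O$ be generated by the first pair on $[0,t_{k-1}]$ and the second pair on $[t_k,1]$.

If $J\not\subset I_l$, then $X_l^k=X_l^{k-1}$ is $\mathscr O$-measurable. If $J\subset I_l$, open gaps of length $r$ on the two sides of $J$. By (A) and \eqref{e.gap},
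\[
X^k_l=\lim_{r\to0}Z^{i_l}_J(F_{l,r},G_{l,r}),\qquad X_l^{k-1}=\lim_{r\to0}\tilde Z^{i_l}_J(F_{l,r},G_{l,r})\quad\text{in }L^2,
\]
with the same nonnegative $\mathscr O$-measurable functions $F_{l,r},G_{l,r}$. Over $J$, both pairs are independent of $\mathscr O$, and they have the same first, second, and cross moments. So $X^k$ and $X^{k-1}$ have the same conditional mean and covariance given $\mathscr O$.

Let $\Phi$ be smooth with bounded derivatives. A Taylor expansion around the common conditional mean gives
\[
\big|\E\Phi(X^k)-\E\Phi(X^{k-1})\big|\le C\sum_l\sum_{k'\in\{k-1,k\}}\E\big|X^{k'}_l-\E[X^{k'}_l\,|\,\mathscr O]\big|^3 .
\]
Each summand concerns a single SHF and equals the $J$th term in Lemma~\ref{l.infl} for that SHF. Summing over $k$ and letting $m\to\infty$ proves the claim.
\end{proof}

\begin{lem}\label{l.exist}
Let $\zeta^1,\ldots,\zeta^n$ be jointly Gaussian white noises with correlation coefficients $1-(a_{ij}+o(1))/(4|\log\e|)$. Then $(Z^{\theta_i,\e}[\zeta^i])_{i\le n}$ is tight. In every limit point, the $i$th and $j$th flows form a $(\theta_i,\theta_j;\phi)$-pair with $\phi=(\theta_i+\theta_j-a_{ij})/2$.
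\end{lem}

\begin{proof}
Each component converges to an SHF, which gives tightness. Joint independence of the increments passes to the limit. By the Feynman--Kac formula, the cross moment of the $i$th and $j$th solutions equals the second moment of a single solution with coupling constant
\[
\Big(1-\frac{a_{ij}+o(1)}{4|\log\e|}\Big)\sqrt{\beta_\e(\theta_i)\beta_\e(\theta_j)}=\beta_\e(\phi+o(1)).
\]
The second moment increases with the coupling constant. For each fixed parameter, all moments of the solution converge to the delta-Bose moments \cite[Theorem~1.6]{GQT21}. Since $Q^\phi$ is continuous in $\phi$, the cross moment converges to $Q^\phi$. The fourth moments are bounded, so \eqref{e.cross} holds in the limit.
\end{proof}

\subsection{Changing the temperature}

\begin{prop}\label{p.thermal}
Let $(Z,Z')$ be a $(\theta,\theta';\phi)$-pair. Then $\theta+\theta'-2\phi\ge0$. If equality holds, then $\F_I=\F'_I$ for all $I\in\I$.
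\end{prop}

\begin{proof}
Fix $I=[s,t]$ and nonzero $0\le f,g\in C_c(\R^2)$. Put $X:=Z_I(f,g)$ and $X':=Z'_I(f,g)$. Let $\mu$ be the finite measure $\Q^\theta_I$ weighted by $f^{\otimes2}$ at time $s$ and by $g^{\otimes2}$ at time $t$. Write $\tau$ for $\tau(I)$.

Partition $I$ into blocks of level $m$. For a set $S$ of these blocks, let $\mathscr H_S:=\bigvee_{J\in S}(\F_J\vee\F'_J)$, and let
\[
X_S:=\sum_{R\subset S}(-1)^{|S\setminus R|}\,\E[X\,|\,\mathscr H_R]
\]
be the Hoeffding component of $X$. Define $X'_S$ in the same way. By the joint independence of the increments, components with different $S$ are orthogonal, and $X_S$ is $\F_I$-measurable.

Let $\mathcal S_m$ be the set of blocks $J$ with $\tau(J)>0$. By (A) and \eqref{e.cross}, $\E\big[\E[X|\mathscr H_S]\,\E[X'|\mathscr H_S]\big]$ is obtained by composing $Q^\phi$ over the blocks in $S$ with heat kernels over the other blocks. By \eqref{e.tilt}, this equals $\mu[e^{(\phi-\theta)\tau};\mathcal S_m\subset S]$. Inclusion--exclusion, applied also to $(Z,Z)$, gives
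\[
\E X_SX'_S=\mu\big[e^{(\phi-\theta)\tau};\mathcal S_m=S\big],\qquad \E X_S^2=\mu[\mathcal S_m=S].
\]
We also have $\E X'^2=\mu[e^{(\theta'-\theta)\tau}]$. With the deterministic coefficients $w_m(S):=\mu[e^{(\phi-\theta)\tau}\,|\,\mathcal S_m=S]$, we obtain
\[
\E\Big(X'-\sum_Sw_m(S)X_S\Big)^2=\mu\big[e^{(\theta'-\theta)\tau}\big]-\mu\big[w_m(\mathcal S_m)^2\big].
\]
The sigma algebras generated by $\mathcal S_m$ increase with $m$. By Lemma~\ref{l.support} and martingale convergence, $w_m(\mathcal S_m)\to e^{(\phi-\theta)\tau}$ in $L^2(\mu)$. So the right side tends to
\[
\mu\big[e^{(\theta'-\theta)\tau}-e^{2(\phi-\theta)\tau}\big].
\]
This limit is nonnegative and $\mu[\tau>0]>0$, which forces $\theta'-\theta\ge2(\phi-\theta)$. In the case of equality the limit is $0$, so $X'$ is $\F_I$-measurable. Thus $\F'_I\subset\F_I$, and the reverse inclusion follows by symmetry.
\end{proof}

\subsection{Proof of Theorem~\ref{t.all}}
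\eqref{t.a1} Apply Lemma~\ref{l.exist} with a single noise to obtain a $(\theta,\hat\theta;\frac{\theta+\hat\theta}2)$-pair. By Proposition~\ref{p.thermal}, its two flows generate the same sigma algebras. The second flow is therefore a measurable function $T_{\theta,\hat\theta}$ of the first. By Proposition~\ref{p.unique}, the same relation holds in every pair with these parameters. Applying this to $(Z,Z)$ gives $T_{\theta,\theta}Z=Z$. Applying it to a limit point of three solutions driven by one noise gives the composition rule.

\smallskip
\eqref{t.a2} The necessity of $a\ge0$ and the uniqueness in law are Propositions~\ref{p.thermal} and~\ref{p.unique}. Suppose $a\ge0$, and let $Z$ be an SHF($\theta$). Since $\theta'-a=2\phi-\theta$, the flows $Z$ and $\hat Z=T_{\theta,\theta'-a}Z$ form a $(\theta,\theta'-a;\phi)$-pair.

Let $W''$ be a white noise of strength $a$ on $\nu[\hat Z]$, and put $Z'':=\G[\hat Z,W'']$. By Theorem~\ref{t.spacetime}, $Z''$ is an SHF($\theta'$). The flows $Z$ and $\hat Z$ generate the same sigma algebra within each interval, so \eqref{e.indep} shows that $Z$ and $Z''$ have jointly independent increments. Since $\E[Z''_I\,|\,Z]=\hat Z_I$, they satisfy \eqref{e.cross}. Thus $(Z,Z'')$ is a $(\theta,\theta';\phi)$-pair, which proves existence.

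Any such pair $(Z,Z')$ has the law of $(Z,Z'')$. By Theorem~\ref{t.spacetime}\eqref{t.s3}, $W''$ is a fixed measurable function of $(\hat Z,Z'')$. Let $W$ be the same function of $(\hat Z,Z')$. Then $(Z,Z',W)$ has the law of $(Z,Z'',W'')$, which gives \eqref{e.as}. Any white noise that satisfies \eqref{e.as} is given by this function, so $W$ is unique.

\smallskip
\eqref{t.a3} Write $\sim$ for almost sure mutual absolute continuity. By \eqref{e.as} and Lemma~\ref{l.class}, it suffices to show that the maps $T$ preserve the class of $\nu$. Since $T_{\theta,\hat\theta}$ and $T_{\hat\theta,\theta}$ are inverse to each other, we need only treat those that lower the parameter.

Let $Z$ be an SHF($\theta$) and $Z':=\G[Z,W]$ with strength $a>0$. Then $(Z',Z)$ is a $(\theta+a,\theta;\theta)$-pair. By Part~\eqref{t.a2}, $Z=\G[T_{\theta+a,\theta-a}Z',W']$ for a white noise $W'$ of strength $a$. Two applications of Lemma~\ref{l.class} give
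\[
\nu[Z']\sim\nu[Z]\sim\nu[T_{\theta+a,\theta-a}Z'].
\]
As $\theta\in\R$ and $a>0$ are arbitrary, the proof is complete. \qed

\subsection{Proof of Corollaries~\ref{c.mart} and~\ref{c.limit}}
In Corollary~\ref{c.mart}, the martingale property gives $\E Z_I\otimes Z'_I=\E Z_I^{\otimes2}$. So \eqref{e.cross} holds with $\phi=\theta$, and the conclusion follows from Theorem~\ref{t.all} applied to $(Z,Z')$ and to $(Z',Z)$.

In Corollary~\ref{c.limit}, Lemma~\ref{l.exist} gives tightness and shows that every limit point is a $(\theta,\theta';\frac{\theta+\theta'-a}2)$-pair. Theorem~\ref{t.all}\eqref{t.a2} identifies its law. \qed

\appendix
\section{Influence of a short interval}\label{s.app}

We prove Lemma~\ref{l.infl}. The input is \cite[Theorem~1.2]{LZ24}: for each integer $n\ge2$, the $n$th moment of $Z_{0,1}(U_\e,1)$ is at most $|\log\e|^{\binom n2+o(1)}$, where $U_\e$ is the uniform density on a ball of radius $\e$. That paper uses the normalization of \cite{CSZ23}, which differs from ours by a rescaling and a shift of $\theta$.

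The heat kernel $\hk_r$ is bounded by a sum of translates of $U_{\sqrt r}$ with coefficients of bounded total. The moments of $Z_{0,t}(U_\e,1)$ increase with $t$, since it is a martingale. The moment kernels are also symmetric and translation invariant. Hence, for all $n$ and $\alpha>0$, uniformly in $x\in\R^2$, $r\le1$, and $0\le s\le t\le1$,
\[
\|Z_{s,t}(\hk_r(\cdot-x),1)\|_n+\|Z_{s,t}(1,\hk_r(\cdot-x))\|_n\le Cr^{-\alpha}.
\]
For $0\le f\in C_c(\R^2)$, the mean of $Z_{s,t}(f,\hk_r(\cdot-x))$ is at most $Ce^{-|x|}$. Interpolating between $L^1$ and $L^{2n}$ gives
\begin{equation}\label{e.ptwise}
\|Z_{s,t}(f,\hk_r(\cdot-x))\|_n\le Cr^{-\alpha}e^{-|x|/2n},
\end{equation}
and the same bound holds with the two arguments exchanged.

Let $I=[s,t]$ and $\delta=2^{-m}$ with $m$ large. Blocks outside $I$ contribute nothing, so let $J=[c,d]\subset I$ be a block of level $m$. Put $D:=X-\E[X\,|\,\F_{J^c}]$. We show that $\E|D|^3\le C\delta^{9/8}$ uniformly in $J$, which implies the lemma. Write $R_v:=Q_v-P_v^{\otimes2}$, which has a nonnegative kernel.

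\smallskip
\noindent\emph{Step 1: opening a gap.} Let $r:=\delta^6$. If $d<t$, put $G(y):=Z_{d+r,t}(\hk_r(y-\cdot),g)$. If $d=t$, put $G:=g$. Let $X':=Z_{s,d}(f,G)$, which equals $X$ when $d=t$. When $d<t$, the variable $X'$ is the conditional expectation of $X$ given $\F_{[d,d+r]^c}$. By \eqref{e.gap}, \eqref{e.Q}, and \eqref{e.L},
\begin{align*}
\|X-X'\|_2^2&=\ip{Q_{d-s}f^{\otimes2},R_rQ_{t-d-r}g^{\otimes2}}\\
&\le C\int_{u+u'+u''=r}\log\frac eu\;\jf(u')\,\log\frac e{u''}\le Cr\log^2\frac er .
\end{align*}
Put
\[
D':=X'-\E[X'\,|\,\F_{J^c}]=Z_{s,d}(f,G)-Z_{s,c}(f,P_\delta G).
\]
Then $\|D-D'\|_2\le C\delta^2$ and $\|D-D'\|_4\le4\|X\|_4$. By the Cauchy--Schwarz inequality, $\E|D-D'|^3\le C\delta^2$. It remains to prove that $\E D'^4\le C\delta^{3/2}$.

When $d<t$, we have $G=\hk_{r/2}*G'$ with $G'(y):=Z_{d+r,t}(\hk_{r/2}(y-\cdot),g)$. H\"older's inequality gives $\|G\|_\infty\le Cr^{-1/n}\|G'\|_{L^n(\d y)}$. Taking $n$ large and $\alpha$ small in \eqref{e.ptwise}, we get
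\begin{equation}\label{e.Gsup}
\E\|G\|_\infty^4\le C\delta^{-1/4}.
\end{equation}

\smallskip
\noindent\emph{Step 2: a martingale bound.} The function $G$ is independent of $\F_{[0,d]}$. We condition on it, and treat it as a fixed nonnegative, bounded, continuous function. The process $L_u:=Z_{s,u}(f,P_{d-u}G)$, $u\in[c,d]$, is a martingale with $L_d-L_c=D'$.

This martingale is continuous. Indeed, the flow is vaguely continuous, and $Z_{s,u}(f,e^{|\cdot|})$ is dominated by the nonnegative martingale $Z_{s,u}(f,P_{d-u}e^{|\cdot|})$, so no mass escapes to infinity.

Let $K(\by):=\hk_{2\delta}(y_\rr)$. For $u''\le\delta$ we have $\ip{\hk_{2u''},\hk_{2\delta}}\ge1/(8\pi\delta)$. So \eqref{e.Q} gives $R_v1\le8\pi\delta\,R_vK\le8\pi\delta\,Q_vK$ for $v\le\delta$. By Lemma~\ref{l.cond}, for dyadic $u\in[c,d]$,
\[
\E\big[(L_d-L_u)^2\,\big|\,\F_{[0,u]}\big]=Z_{s,u}(f,\cdot)^{\otimes2}\big[R_{d-u}G^{\otimes2}\big]\le\E\big[V\,\big|\,\F_{[0,u]}\big],
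\]
where
\[
V:=8\pi\delta\|G\|_\infty^2\,Z_{s,d}(f,\cdot)^{\otimes2}K=8\pi\delta\|G\|^2_\infty\int\d x\,Z_{s,d}(f,\hk_\delta(\cdot-x))^2 .
\]
Sample $L$ along a fine dyadic grid $u_0<\cdots<u_n$ of $[c,d]$, and let $A_k$ be the predictable quadratic variation of the sampled martingale. The last bound says that $\E[A_n-A_k\,|\,\F_{[0,u_k]}]\le\E[V\,|\,\F_{[0,u_k]}]$. As in the Garsia--Neveu lemma,
\[
\E A_n^2\le2\sum_k\E\big[(A_{k+1}-A_k)(A_n-A_k)\big]\le2\,\E[A_nV],
\]
so $\E A_n^2\le4\E V^2$. Burkholder's inequality \cite[Theorem~21.1]{Bur73} gives
\[
\E(L_d-L_c)^4\le C\,\E A_n^2+C\,\E\max_k|L_{u_{k+1}}-L_{u_k}|^4 .
\]
As the grid is refined, the last term vanishes by continuity, Doob's inequality, and dominated convergence. By Minkowski's inequality and \eqref{e.ptwise} with $\alpha=1/16$,
\[
\E V^2\le C\delta^{2-1/4}\|G\|_\infty^4 .
\]
Averaging over $G$ and using \eqref{e.Gsup} gives $\E D'^4\le C\delta^{3/2}$. \qed

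\begin{thebibliography}{BCC+26}

\bibitem[BCC+26]{BCC26} Q.~Berger, F.~Caravenna, J.~Clark, A.~Dunlap, Y.~Gu, Z.~Liu, S.~Nakajima, R.~Sun, L.-C.~Tsai, Z.~Xie, and N.~Zygouras. The critical 2D KPZ process. arXiv:2610.31614.

\bibitem[Bog98]{Bog98} V.~I. Bogachev. \emph{Gaussian Measures}. American Mathematical Society, 1998.

\bibitem[Bur73]{Bur73} D.~L. Burkholder. Distribution function inequalities for martingales. \emph{Ann. Probab.} 1, 1973.

\bibitem[CD25]{CD25} F.~Caravenna and A.~Donadini. Enhanced noise sensitivity, 2D directed polymers and stochastic heat flow. Preprint, 2025.

\bibitem[Cla22]{Cla22} J.~Clark. Continuum models of directed polymers on disordered diamond fractals in the critical case. arXiv:1908.07120.

\bibitem[Cla23]{Cla23} J.~Clark. The conditional Gaussian multiplicative chaos structure underlying a critical continuum random polymer model on a diamond fractal. arXiv:1908.08192.

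\bibitem[CM23]{CM23} J.~Clark and B.~Mian. On planar Brownian motion singularly tilted through a point potential. Preprint, 2023.

\bibitem[CM24]{CM24} J.~Clark and B.~Mian. Continuum polymer measures corresponding to the critical 2d stochastic heat flow. arXiv:2409.01510.

\bibitem[CSZ19]{CSZ19} F.~Caravenna, R.~Sun, and N.~Zygouras. The Dickman subordinator, renewal theorems, and disordered systems. \emph{Electron. J. Probab.} 24, 2019.

\bibitem[CSZ23]{CSZ23} F.~Caravenna, R.~Sun, and N.~Zygouras. The critical 2d stochastic heat flow. \emph{Invent. Math.} 233, 2023.

\bibitem[CT25]{CT25} J.~Clark and L.-C.~Tsai. Conditional GMC within the stochastic heat flow. arXiv:2507.16056.

\bibitem[DHP26]{DHP26} H.~Drillick, J.~Hou, and S.~Parekh. A universality result for the critical 2d stochastic heat flow. arXiv:2609.15832.

\bibitem[GPS18]{GPS18} C.~Garban, G.~Pete, and O.~Schramm. The scaling limits of near-critical and dynamical percolation. \emph{J. Eur. Math. Soc.} 20, 2018.

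\bibitem[GQT21]{GQT21} Y.~Gu, J.~Quastel, and L.-C.~Tsai. Moments of the 2D SHE at criticality. \emph{Probab. Math. Phys.} 2, 2021.

\bibitem[GT25]{GT25} Y.~Gu and L.-C.~Tsai. Stochastic heat flow is a black noise. arXiv:2506.16484.

\bibitem[Kah85]{Kah85} J.-P. Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9, 1985.

\bibitem[LX26]{LX26} Z.~Liu and Z.~Xie. Moments comparison inequalities for critical 2d stochastic heat flow, polymers and GMC. arXiv:2609.12820.

\bibitem[LZ24]{LZ24} Z.~Liu and N.~Zygouras. On the moments of the mass of shrinking balls under the critical 2d stochastic heat flow. arXiv:2410.14601.

\bibitem[QRV22]{QRV22} J.~Quastel, A.~Ram\'irez, and B.~Vir\'ag. KPZ fluctuations in the planar stochastic heat equation. Preprint, 2022.

\bibitem[Sha16]{Sha16} A.~Shamov. On Gaussian multiplicative chaos. \emph{J. Funct. Anal.} 270, 2016.

\bibitem[Tsa24]{Tsa24} L.-C. Tsai. Stochastic heat flow by moments. arXiv:2410.14657.

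\bibitem[Tsi04]{Tsi04} B.~Tsirelson. Nonclassical stochastic flows and continuous products. \emph{Probab. Surv.} 1, 2004.

\end{thebibliography}

\end{document}
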